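# Dualities through dualizability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the ∞-category of rigid symmetric monoidal $(\infty,n)$-categories has a contractible automorphism group. This gives a homomorphism from the automorphisms of the ∞-category of $(\infty,n)$-categories with adjoints to the automorphisms of the free fully dualizable object, and we show that it is bijective on $\pi_i$ for $i\ge n$. Assuming the cobordism hypothesis, we prove that it is an equivalence for every $n$. Together with a computation announced by Lurie, this establishes for $n\neq4$ the conjecture that the dualities of $(\infty,n)$-categories with adjoints form the group $\mathrm{PL}(n)$.

**Contents**

1. Introduction
2. Higher categories with adjoints
3. A module-theoretic approach
4. Free rigid categories through cones
5. Automorphisms of rigid categories
6. Dualities through dualizable objects
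7. Equivalences through h-cobordisms
8. Classification of dualities

## 1. Introduction

An $(\infty,n)$-category has $2^n$ opposites, one for each set of dimensions in which its cells can be reversed. Toën [To05] and Barwick and Schommer-Pries [BSP21] proved that there are no other dualities: the automorphism group of the ∞-category of $(\infty,n)$-categories is $(\mathbb Z/2)^n$. Shulman [Sh18] showed how a group acting on a base of enrichment gives rise to contravariant morphisms and duality involutions. From that point of view, the automorphism group tells us which kinds of variance are possible.

The answer changes when cells have adjoints. In a 2-category with adjoints, taking mates identifies $C^{\mathrm{op}}$ with $C^{\mathrm{co}}$. It does so in two ways, which differ by the double adjoint, so the reflections are now joined by rotations. Ferrer et al. [F+24, Conjecture 5.3] conjectured that the ∞-category $\mathsf{Adj}_n$ of $(\infty,n)$-categories with adjoints has automorphism group $\mathrm{PL}(n)$, the group of piecewise linear homeomorphisms of $\mathbb R^n$. Their proposal for dagger $n$-categories with unitary duals rests on this conjecture.

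We prove the following classification.

**Theorem 1.1.** *Assume the framed cobordism hypothesis in dimensions at most $n$. Then $\operatorname{Aut}(\mathsf{Adj}_n)$ is equivalent, as a group, to the group of symmetric monoidal automorphisms of $\mathrm{Bord}_n^{\mathrm{fr}}$.*

Lurie [Lu09, Remark 2.4.30] has announced that the latter group is $\mathrm{PL}(n)$ for $n\ne4$. Granting this, Theorem 1.1 proves the conjecture for every $n\neq4$. For $n=4$ it reduces the conjecture to the corresponding question about bordisms. Even without Lurie's computation, it shows that every autoequivalence of $\mathsf{Adj}_n$ is equivalent to the identity or to $(-)^{\mathrm{op}}$.

We prove neither Lurie's computation nor the cobordism hypothesis, for which see [BD95, Lu09, GP21]. The former is not used below, and the latter enters only through Lemma 7.1. The next theorem is independent of both.

**Theorem 1.2.** *For every $n$, the ∞-category of rigid symmetric monoidal $(\infty,n)$-categories has a contractible automorphism group. For $n\geq1$, the group $\operatorname{Aut}(\mathsf{Adj}_n)$ maps to the automorphism group of the free rigid symmetric monoidal $(\infty,n)$-category on one object, by a homomorphism that is bijective on $\pi_i$ for all $i\ge n$.*

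The proof compares a category $C$ with adjoints to the free rigid symmetric monoidal category $FC$ that it generates. One should picture the cells of $FC$ as bordisms carrying string diagrams labelled in $C$. Forgetting the labels gives a functor $FC\to F(\mathrm{pt})$, whose fibre $TC$ over the generating object consists of the diagrams drawn on discs. By the first half of Theorem 1.2, a duality can change the map $FC\to F(\mathrm{pt})$ only by an automorphism of its codomain. If we knew that $C\simeq TC$, we would be nearly finished.

We cannot prove that, and the picture suggests why. The "discs" in question are only required to be h-cobordant to the standard one, so they may include exotic 4-discs. We get around this in three steps. First we show that $C\to TC$ is an equivalence on top-dimensional cells. Then we use h-cobordism theory to deduce that, for a pasting diagram, it is an equivalence near each cell of the diagram. Finally, a projectivity argument shows that no duality can move $C$ inside $TC$.

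Several ideas are borrowed. The first step develops the observation of Day and Street [DS97] that $C^{\mathrm{op}}$ is dual to $C$ among profunctors. That rigidity forces higher dualizability is known in many cases [Ga15, GS18, BJS21, SSS26], and the picture of $FC$ is that of the factorization homology with adjoints proposed in [AF17]. Our calculations in $FC$ use Masuda's algebraic form of the cobordism hypothesis with singularities [Ma26]; see also [Stw26]. The minimality argument in Lemma 5.2 is modelled on Kan's theorem on cogroups [Ka58].

Section 2 gives definitions and a precise statement. Section 3 treats top-dimensional cells. Sections 4–6 prove Theorem 1.2. The geometry appears in Section 7, and Section 8 completes the proof of Theorem 1.1.

## 2. Higher categories with adjoints

From now on, *$n$-category* means univalent $(\infty,n)$-category, and "unique" means unique up to contractible choice. We write $\iota_kC$ for the underlying $k$-category of $C$. Identities count as cells, in every dimension.

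Let $c_k$ be the walking $k$-cell, with generator $\alpha_k$ and boundary $\partial c_k$. We write $f$ for $\alpha_1$. Let $\Sigma X$ have objects $0,1$, with $X$ as its only nontrivial hom-category, and put
$$[s](X_1,\dots,X_s)=\Sigma X_1\vee\dots\vee\Sigma X_s.$$
The objects of $\Theta_n$ are those of this form with all $X_l\in\Theta_{n-1}$, starting from $\Theta_0=\{\mathrm{pt}\}$. They are dense in $\mathsf{Cat}_n$, and each is the colimit of its generating cells.

**Definition 2.1.** Let $\mathsf{Adj}_n\subset\mathsf{Cat}_n$ consist of the $n$-categories whose $k$-cells have both adjoints for $0<k<n$. Let $\mathsf{Rig}_n$ consist of the commutative monoids in $\mathsf{Adj}_n$ whose objects have duals, with no condition when $n=0$. We call these **rigid**. Write
$$L_n:\mathsf{Cat}_n\to\mathsf{Adj}_n,\qquad F_n:\mathsf{Cat}_n\to\mathsf{Rig}_n$$
for the free functors. Put $\mathbb F_n=F_n(\mathrm{pt})$, with generator $+$ and dual $-$, and put $G_n=\operatorname{Aut}(\mathbb F_n)$. Let $T_nY$ be the fibre of $F_nY\to\mathbb F_n$ over $+$.

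We often omit $n$. There is a natural map $LY\to TY$, and $TLY=TY$. The subcategory $\mathsf{Adj}_n$ is closed under limits and colimits [BV26, §2]. The category $\mathsf{Rig}_n$ is semiadditive, and its group objects are the connective spectra. Delooping $B:\mathsf{Rig}_{n-1}\to\mathsf{Rig}_n$ is fully faithful, and its image consists of the objects with connected $\iota_0$.

The framed cobordism hypothesis says that $\mathbb F_n\simeq\mathrm{Bord}^{\mathrm{fr}}_n$. Here is the precise form of our results.

**Theorem 2.2.** *The group $\operatorname{Aut}(\mathsf{Rig}_n)$ is contractible. For $n\ge1$, passage to commutative monoids induces a homomorphism*
$$\rho:\operatorname{Aut}(\mathsf{Adj}_n)\to G_n$$
*that is bijective on $\pi_i$ for $i\geq n$. If the framed cobordism hypothesis holds in dimensions at most $n$, then $\rho$ is an equivalence.*

The rest of this section collects elementary tools.

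A *subcategory* is a monomorphism. A map in $\mathsf{Adj}_n$ or $\mathsf{Rig}_n$ is **generating** if it factors through no proper subobject. A functor is **$d$-surjective** if, for $j\le d$, every lift of the boundary of a $j$-cell extends to a lift of the cell. It is **$d$-faithful** if it is an equivalence on the hom-categories between parallel $d$-cells. These two classes form a factorization system [L+24, §5.3, with shifted indices].

**Lemma 2.3.** *Let $d<m\le n$. If $Y'\to Y$ is a $d$-surjective functor from an $m$-category to an $n$-category, then $L_mY'\to L_nY$ is $d$-surjective.*

*Proof.* Factor it as a $d$-surjective map $L_mY'\to D$ followed by a $d$-faithful map. Cells of $D$ of dimension at most $d$ have adjoints because they come from $L_mY'$. The higher ones have adjoints because they do in $L_nY$. By orthogonality $Y\to L_nY$ lifts to $D$, so $D\to L_nY$ has a section under $L_mY'$. Our map is thus a retract of a $d$-surjective one. ∎

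We also use *induction on cells*. Suppose that $C$ is obtained from $D$ by freely adding adjoints and cells of dimension at least $k$, and that the cells of $D$ below dimension $k$ already have adjoints. Then each $k$-cell of $C$ with boundary in $D$ is a vertical composite of whiskered iterated adjoints of new $k$-cells and $k$-cells of $D$. Indeed, take the lower cells of $D$, these composites, and all higher cells between them. After completion they form a category with adjoints over $C$, and the universal property gives a section under $D$. The same reasoning applies to pushouts and to rigid categories.

In particular, the 1-cells of $L\theta$, for $\theta\in\Theta_n$, are words in the iterated adjoints $x^{(j)}$ of the edges $x$. The 1-cells of $FY$ are represented by oriented 1-manifolds carrying beads. A bead is either an iterated adjoint of a 1-cell of $Y$ or a power of a Serre automorphism. The latter occur because the adjoints of evaluation differ from coevaluation by Serre automorphisms [Lu09, §4.2].

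Let $\mathrm{Cosp}_n$ be the rigid $n$-category of iterated cospans of finite spaces under disjoint union [Ha18]. Sending $+$ to a point gives a functor $FY\to\mathbb F\to\mathrm{Cosp}_n$. Thus every cell of $FY$ has an **underlying space**, the apex of its image. This makes the number of points of an object well defined, and also the arcs and the number of loops of a 1-cell.

The group completion of $\mathbb F$ is the sphere spectrum, so each object also has a **charge** in $\mathbb Z$. Charge is preserved by 1-cells. For $n\ge1$ it follows that $G_n\subset\iota_0\mathbb F_n$ has two components, those of $+$ and $-$. We write $G_n^0$ for the component of $+$. The group $G_0$ is trivial.

Finally, let $V=B^k\mathrm{Cosp}_{n-k}$. For $Y\to V$, let $Y_\varnothing\subset Y$ be the fibre over the unit. It consists of the cells whose image has empty apex, which we call *empty*.

**Lemma 2.4.** *The functor $Y\mapsto Y_\varnothing$ on $\mathsf{Cat}_n/V$ preserves colimits. Moreover $(LY)_\varnothing=L(Y_\varnothing)$ and $(FY)_\varnothing=F(Y_\varnothing)$.*

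*Proof.* A composite is empty exactly when all its factors are. So for $\theta=[s](X_1,\dots,X_s)$ over $V$, the category $\theta_\varnothing$ is a disjoint union of wedges of the $\Sigma((X_l)_\varnothing)$. By induction it is the colimit of the empty parts of the generating cells of $\theta$. Hence pullback of presheaves on $\Theta_n$ respects the Segal maps. It also respects the completeness maps, since an equivalence is empty exactly when its source is. Our functor therefore preserves colimits and has a right adjoint $\Pi$.

A tensor product is empty exactly when its factors are, so this adjunction lifts to symmetric monoidal categories. The empty part of $\Pi C$ is $C$. A nonempty cell of $V$ has a unique lift to $\Pi C$ extending any lift of its boundary. Thus $\Pi$ preserves having adjoints and being rigid, and the two formulas follow by adjunction. ∎

Sending the relevant generators to a point gives the following.

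**Corollary 2.5.**

1. *For $\theta\in\Theta_n$, the space $\iota_0L\theta$ is the set of objects of $\theta$.*
2. *The map $L\partial c_k\to Lc_k$ is an equivalence on $\iota_{k-1}$.*
3. *The cells of $FY$ with empty underlying space form a terminal category. In particular $\iota_0BFY$ is contractible, and the fibre of $FY\to\mathbb F$ over the unit is terminal.* ∎

## 3. A module-theoretic approach

In this section we prove the following comparison, for $n\geq1$.

**Theorem 3.1.** *For $C\in\mathsf{Adj}_n$, the functor $C\to T_nC$ is $(n-1)$-faithful.*

We will evaluate cells of $TC$ in iterated presheaves on $C$. Fix an uncountable regular cardinal $\kappa$ larger than the categories under discussion. Let $\mathsf{Pr}_\kappa$ consist of the $\kappa$-presentable categories and the left adjoints preserving $\kappa$-compact objects. Following [Ste20, Ao25], let $\mathcal V_0$ be the category of spaces and put $\mathcal V_{r+1}=\mathrm{Mod}_{\mathcal V_r}(\mathsf{Pr}_\kappa)$.

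There are symmetric monoidal left adjoints $\mathcal P_r:\mathsf{Cat}_r\to\mathcal V_r$. To form $\mathcal P_{r+1}C$, apply $\mathcal P_r$ to the homs of $C$ and take enriched presheaves. Every $\mathcal V_r$-module is thereby an $(r+1)$-category. For $r\ge1$ its homs are $\mathcal V_{r-1}$-modules, with bilinear composition. We suppress the restriction to $\kappa$-compact objects in these homs.

We use the following standard facts.

* We have $\mathcal V_n(\mathcal PC,\mathcal PD)=\operatorname{Fun}(C\times D^{\mathrm{op}},\mathcal V_{n-1})$, with composition by coends. A functor $u$ induces an adjunction $u_!\dashv u^*$.
* The object $\mathcal PC$ is dual to $\mathcal P(C^{\mathrm{op}})$. Evaluation and coevaluation are given by the hom-functor.
* The Yoneda functor $C\to\mathcal V_n(1,\mathcal PC)$ is $(n-1)$-faithful, by the enriched Yoneda lemma and induction.
* *Passage to adjoints* [Ste20]: in a $\mathcal V_r$-module with $r\ge1$, a cosimplicial object whose structure maps have left adjoints has a limit, namely the colimit along those left adjoints. Module maps therefore preserve this limit.

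Call every cell *0-proper* and *0-adjunctible*. A cell is **$j$-proper** if it has a right adjoint whose unit and counit are $(j-1)$-proper. It is **$j$-adjunctible** if it lies in a doubly infinite chain of adjoints whose units and counits are $(j-1)$-adjunctible. Both classes are closed under composition and preserved by functors. An object is $n$-dualizable when it has a dual with $(n-1)$-adjunctible evaluation and coevaluation.

The next lemma is known; see [Ar17, SS23].

**Lemma 3.2.** *A $(j+1)$-proper cell is $j$-adjunctible. If $j\geq1$, its left and right adjoints agree.*

*Proof.* Let $j\geq1$ and $p\dashv q$, with unit $\eta$ and counit $\varepsilon$. Taking right adjoints in the triangle identities shows that $\varepsilon^R$ and $\eta^R$ exhibit $q\dashv p$. By induction $\eta$ and $\varepsilon$ are $(j-1)$-adjunctible, and hence so are their right adjoints. ∎

**Lemma 3.3.** *Let $D$ be an $n$-category whose 1-cells have adjoints, with $n\ge2$. A cell of $\operatorname{Fun}(D,\mathcal V_{n-1})$ is $j$-proper if its components at all objects of $D$ are.*

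*Proof.* For arbitrary $D$, we claim that a cell has a right adjoint if its components do and, in the case of a 1-cell, the mates of its naturality squares are invertible. Adjoints in a limit of higher categories are detected termwise, so it suffices to take $D=\Sigma X$. A functor $\Sigma X\to\mathcal V_{n-1}$ is a morphism $X\otimes A\to A'$, which reduces us to $D=c_1$. There the claim for 1-cells is the usual mate criterion [Ha21]. For higher cells it holds because the homs of an arrow category are pullbacks.

Now suppose that a 1-cell $x$ of $D$ has a left adjoint. Then the mate of the naturality square at $x$ is conjugate to the naturality equivalence at $x^L$, so it is invertible. The lemma follows by induction on $j$. ∎

**Proposition 3.4.** *For $u:C\to D$ in $\mathsf{Adj}_n$, the 1-cell $u_!$ of $\mathcal V_n$ is $n$-proper. If $D$ is rigid, the induced module map $\bar u:\mathcal PD\otimes\mathcal PC\to\mathcal PD$ is $n$-proper in $\mathrm{Mod}_{\mathcal PD}(\mathcal V_n)$.*

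*Proof.* The components of the unit and counit of $u_!\dashv u^*$ are obtained by applying $\mathcal P_{n-1}$ to the functors
$$C(x,y)\to D(ux,uy),\qquad \int^{c}D(a,uc)\times D(uc,b)\to D(a,b).$$
The coend is computed by a bar construction, so it lies in $\mathsf{Adj}_{n-1}$. By induction these components are $(n-1)$-proper, and Lemma 3.3 applies.

The 1-cell underlying $\bar u$ is $\mu_!$, where $\mu(d,c)=d\otimes uc$. Its right adjoint is $\mathcal PD$-linear because the objects of $D$ have duals. The linear unit and counit lie in $\operatorname{Fun}(D^{\mathrm{op}}\times C^{\mathrm{op}}\times C,\mathcal V_{n-1})$ and $\operatorname{Fun}(D^{\mathrm{op}},\mathcal V_{n-1})$. Their components are among those for $\mu_!$, so Lemma 3.3 applies again. ∎

**Lemma 3.5.** *Let $p:X\to Y$ be an $r$-proper 1-cell in a $\mathcal V_r$-module, with $r\ge1$, and let $q$ be its right adjoint. Suppose that precomposition with $p$ is conservative. Then $h:Y\to Z$ is $(r-1)$-adjunctible if $hp$ is, and $g:Z\to Y$ is $(r-1)$-adjunctible if $qg$ is.*

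*Proof.* We induct on $r$, the case $r=1$ being vacuous. Let $\varepsilon:pq\to1$ be the counit. By Lemma 3.2, $p$ and $q$ are $(r-1)$-adjunctible and $q\dashv p$. Also $\varepsilon$ and $\varepsilon^R$ are $(r-2)$-adjunctible.

The bar construction $(pq)^{\bullet+1}$ has colimit $1_Y$, because it splits after composition with $p$. Its structure maps have right adjoints. Thus $h$ is the colimit of the 1-cells $h_i=h(pq)^{i+1}$, each of which has both adjoints. Taking mates exchanges left and right adjoints of 2-cells, so the structure maps of $h_\bullet^R$ and $h^L_\bullet$ have left adjoints. Their limits therefore exist and are preserved by composition. Hence
$$\operatorname{Map}(hy,z)\simeq\lim_i\operatorname{Map}(y,h_i^Rz)\simeq\operatorname{Map}\bigl(y,(\lim_i h_i^R)z\bigr),$$
compatibly with precomposition. So $\lim h_i^R$ is right adjoint to $h$. Dually $\lim h_i^L$ is left adjoint to $h$, and the same argument gives both adjoints of $g$.

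We have $qh^R=(hp)^R$ and $qh^L=(hp)^L$, and similarly for $g$. So the adjoints of a 1-cell of either kind are of the other kind. It remains to treat the units and counits of adjunctions between an $h$ and a $g$.

Every whiskering of $\varepsilon$ is $(r-1)$-proper. Precomposition with it is conservative, since it is the augmentation of a simplicial colimit. So the inductive hypothesis applies to it. Suppose $h\dashv g$, with unit $\eta_h$ and counit $\varepsilon_h$. Then $\varepsilon_h\circ h\varepsilon g$ is the counit of $hp\dashv qg$, so $\varepsilon_h$ is $(r-2)$-adjunctible. The formulas
$$(\varepsilon^Rgh)\circ\eta_h=p(q\eta_h)\circ\varepsilon^R,\qquad q\eta_h=(qgh\varepsilon)\circ(\eta_{hp}\,q)$$
show the same for $\eta_h$. For $g\dashv h$, reverse the 2-cells in these formulas and exchange $\varepsilon$ with $\varepsilon^R$. ∎

**Proposition 3.6.** *For $C\in\mathsf{Adj}_n$, the object $\mathcal PC$ is $n$-dualizable.*

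*Proof.* Choose a set $S$ and an essentially surjective functor $u:S\to C$. The evaluation and coevaluation of $\mathcal PS$ are composites of the 1-cells induced by $S\times S\leftarrow S\to\mathrm{pt}$ and their adjoints. They are $(n-1)$-adjunctible by Proposition 3.4 and Lemma 3.2. So is $u^*u_!$.

Put $p=(u^{\mathrm{op}}\times u)_!$, with right adjoint $q$. Then $\mathrm{ev}\circ p$ and $q\circ\mathrm{coev}$ are the transposes of $u^*u_!$ under the duality of $\mathcal PS$. They are therefore $(n-1)$-adjunctible. Now apply Lemma 3.5. ∎

*Proof of Theorem 3.1.* For a symmetric monoidal $(n+1)$-category $\mathcal W$, let $\mathrm{Ar}(\mathcal W)$ be the oplax arrow category of Johnson-Freyd and Scheimbauer [JS17]. It is a category object over $\mathcal W$ in symmetric monoidal categories. Its fibre over $(X,Y)$ is $\mathcal W(X,Y)^o$, where $o$ reverses the cells of odd dimension. By [JS17, Theorem 7.6], its $n$-dualizable objects are the $n$-proper 1-cells between $n$-dualizable objects.

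An $n$-dualizable object $Y$ determines a functor $\mathbb F\to\mathcal W$. Put
$$U(\mathcal W,Y)=\{1\}\times_{\mathcal W}\mathrm{Ar}(\mathcal W)\times_{\mathcal W}\mathbb F .$$
This is a symmetric monoidal category over $\mathbb F$, with fibre $\mathcal W(1,Y)^o$ over $+$. It is natural in $\mathcal W$. By composition in $\mathrm{Ar}(\mathcal W)$, it is also functorial for $n$-proper 1-cells in $Y$. For $Y=1$ it is $\mathbb F\times\mathcal W(1,1)^o$.

Write $Y_C=\mathcal P(C^o)$ and $\widehat C=\mathcal V_n(1,Y_C)^o$. By Propositions 3.4 and 3.6, the Yoneda functor $C\to\widehat C\to U(\mathcal V_n,Y_C)$ takes objects to $n$-dualizable objects. Since $C$ has adjoints, it extends to a symmetric monoidal functor on $FC$, over $\mathbb F$.

Given $u:C\to D$ with $D$ rigid, base change to $Y_D$-modules followed by $\bar u$ gives a symmetric monoidal functor $U(\mathcal V_n,Y_C)\to\widehat D$. Apply this to $C\to FC$ and $\mathrm{pt}\to\mathbb F$. We obtain a commutative diagram
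$$\begin{array}{ccccc}FC&\to&U(\mathcal V_n,Y_C)&\to&\widehat{FC}\\ \downarrow&&\downarrow&&\downarrow\\ \mathbb F&\to&U(\mathcal V_n,1)&\to&\widehat{\mathbb F}.\end{array}$$
The outer rectangle is the Yoneda square, since both are symmetric monoidal and they agree on the arrow $C\to\mathrm{pt}$.

Taking vertical fibres over the images of $+$ gives maps
$$C\xrightarrow{a}TC\xrightarrow{b}\operatorname{fib}(\widehat C\to\widehat{\mathrm{pt}})\xrightarrow{c}\operatorname{fib}(\widehat{FC}\to\widehat{\mathbb F}).$$
Both $ba$ and $cb$ are limits of $(n-1)$-faithful functors, so they are $(n-1)$-faithful. Apply the two-out-of-six property to the spaces of $n$-cells with a given boundary in $C$. It shows that $a$ is $(n-1)$-faithful. ∎

## 4. Free rigid categories through cones

Let $h:A\to E$ be symmetric monoidal, with $A\in\mathsf{Rig}_{n-1}$ and $E\in\mathsf{Rig}_n$. Its *lax cofibre* $Q$ is the universal symmetric monoidal category under $E$ with a monoidal lax transformation $\lambda:1\Rightarrow h$. Masuda [Ma26, Theorems C and D] proves the following, without the cobordism hypothesis:

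* $Q$ is naturally equivalent to the lax fibre of $BA\to BE$;
* $E\to Q\to BA$ is both a fibre sequence and a cofibre sequence;
* $Q$ is a rigid $n$-category.

In the lax fibre, $\lambda_z\otimes y$ is a cocartesian lift of $z\in A$. Composition with it therefore identifies $E(hz\otimes y,y')$ with the fibre of $Q(y,y')\to A$ over $z$.

We apply this to $\theta=[s](X_1,\dots,X_s)$. Write $a_0,\dots,a_s$ for its objects and $f_1,\dots,f_s$ for the edges of $[s]$.

**Proposition 4.1.**

1. *There is a fibre and cofibre sequence $\mathbb F_n^{s+1}\to F_n\theta\to\prod_lBF_{n-1}X_l$, and*
$$F_n\theta\simeq F_n[s]\times_{B\mathbb F_{n-1}^s}\prod_lBF_{n-1}X_l .$$
2. *Let $i\le j$, and let $z\in\mathbb F_{n-1}^s$ have $z_l=+$ for $i<l\le j$ and $z_l=1$ otherwise. Put $W_l=\mathbb F_n(+,+)$ for $i\le l\le j$ and $W_l=\mathbb F_n(1,1)$ otherwise. Then the fibre of $F_n[s](a_i,a_j)\to\mathbb F^s_{n-1}$ over $z$ is $W_0\times\dots\times W_s$. A tuple $(w_l)$ corresponds to $w_jf_j\cdots f_{i+1}w_i$ tensored with the remaining $w_l$.*

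*Proof.* Take $E=\mathbb F_n^{s+1}$ and $A=\prod F_{n-1}X_l$. Let $h$ be constant at $a_{l-1}^*\otimes a_l$ on $X_l$.

For rigid $E'$, extending a map $E\to E'$ to $Q$ means lifting $A\to E'$ to the lax coslice under $1$. The objects of that coslice are $(n-1)$-dualizable by [JS17, Theorem 7.6], and its fibres have adjoints. So it is equivalent to lift the $X_l$, that is, to give functors $X_l\to E'(a_{l-1},a_l)$. Hence $Q=F_n\theta$. With the other convention for "lax" one replaces $X_l$ by an opposite in this argument. The conclusion is the same, since the quotient has its own universal property.

The map $h$ factors through $\mathbb F_{n-1}^s$, and lax fibres are stable under pullback. This gives (1). The description of the homs of $Q$ gives (2), after transposing duals. ∎

A 1-cell of $F_nc_1$ has an **image** in $\mathbb F_{n-1}$, and its **degree** is the number of points of that image. Its **degeneration** is the 1-cell of $\mathbb F_n$ obtained from $c_1\to\mathrm{pt}$. Let $M_k$ be the component of $\alpha_k$ in $\operatorname{Map}(c_k,F_nc_k)$, and put
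$$K_n=\operatorname{fib}(G^0_{n-1}\to G_n^0).$$

**Corollary 4.2.**

1. *For $\theta\in\Theta_n$, the space $\iota_0T\theta$ is the set of objects of $\theta$.*
2. *A 1-cell $a_0\to a_1$ or $a_0^*\to a_1^*$ of $Fc_1$ with image $+$ and invertible degeneration lies in $M_1$. A 1-cell $a_0\to a_1$ of degree at most one has image $+$.*
3. *A $k$-cell of $F_nc_k$ lies in $M_k$ if its projections to $F_nc_1$ and $F_{n-1}c_{k-1}$ lie in $M_1$ and $M_{k-1}$. Moreover $M_k\simeq G^0_{n-k}$, so $M_n$ is contractible.*
4. *The 1-cells of $Tc_1$ lying in $M_1$ form a copy of $K_n$. Composition identifies $K_n^{j-i}$ with the space of those 1-cells $i\to j$ of $T[s]$ that have the form in Proposition 4.1(2) with all $w_l$ invertible.*
5. *For $m=n-k+1$, we have $F_nc_k\simeq F_nc_{k-1}\times_{B^{k-1}\mathbb F_m}B^{k-1}F_mc_1$.*

*Proof.* By Corollary 2.5(3) and the fibre sequence, $\iota_0F\theta=\iota_0\mathbb F^{s+1}$. An object over $+$ has one point in one factor and is empty in the others. This gives (1).

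A 1-cell $y\to y'$ with image $z$ can exist only if $hz\otimes y$ and $y'$ have the same charges. This proves the second claim of (2), and excludes $a_0^*\to a_1^*$ in the first. The cell is then $w_1fw_0$. Its degeneration has no loops, so $w_0$ and $w_1$ are invertible, and it lies in $M_1$.

A point of $M_1$ consists of $z\in G^0_{n-1}$, two points of $G^0_n$, and equivalences of each of these with $z$. Thus $M_1\simeq G^0_{n-1}$, and degeneration is the natural map to $G_n^0$. Now (3) follows from Proposition 4.1(1) by induction, and we also get the first claim of (4).

Both spaces in the second claim of (4) lie over $(G_{n-1}^0)^{j-i}$. On fibres, composition sends $(\gamma_{i+1},\dots,\gamma_j)\in(\Omega G_n)^{j-i}$ to $(\gamma_{i+1}^{-1},\gamma_{i+2}^{-1}\gamma_{i+1},\dots,\gamma_j)$. This is an equivalence onto the space of tuples with trivialized product.

Finally, (5) follows by iterating Proposition 4.1(1). Delooping preserves the pullbacks involved, by Corollary 2.5(3). ∎

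Next we show that a cell of $\theta$ is determined, inside $F\theta$, by its degenerations. Let $\mathbb D$ be the chain $c_n\to c_{n-1}\to\dots\to c_0$ of degeneracy maps. Define the right Kan extension
$$R\theta=\lim_{(\theta\to c_k)\in\theta\downarrow\mathbb D}Fc_k .$$

**Proposition 4.3.** *For $\theta\in\Theta_n$, the map $\theta\to F\theta\times_{R\theta}\theta$ is an equivalence.*

*Proof.* We induct on $n$, the case $n=0$ being trivial. The indexing category is a tree with root $\theta\to c_0$. We may therefore pass to fibres over $+$, replacing $F$ by $T$.

There is one branch for each map $\theta\to c_1$. Each of the two constant maps contributes a factor $Tc_n$. The map from $T\theta$ to this factor is constant at an object with contractible component, so the factor can be dropped. The $l$-th surjection has the tree of $X_l$ above it. By Proposition 4.1(1), its contribution to a hom-category is the pullback of a hom-category of $Tc_1$ along $RX_l\to\mathbb F_{n-1}$.

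The surjections separate the objects of $\theta$, so our map is an equivalence on $\iota_0$ by Corollary 4.2(1). For $i>j$ both homs from $i$ to $j$ are empty. For $i\le j$, Proposition 4.1(1) writes the hom-category of the pullback as a product of the following factors:

* $FX_l\times_{RX_l}X_l$ for $i<l\le j$, which is $X_l$ by induction;
* the fibre of $FX_l\to RX_l$ over the unit for each other $l$, which is terminal by Corollary 2.5(3);
* the fibre $N$, through the composite edge, of the map from $T[s](i,j)$ to the product of the $s$ hom-categories of $Tc_1$.

By Proposition 4.1(2), $N$ consists of tuples $(w_l)$ with a trivialization of the total product and, for each $l$, compatible trivializations of $w_{l-1}\cdots w_0$ and $w_s\cdots w_l$. Given the first trivialization, either of the last two determines the other. So $N$ is the fibre over $(1,\dots,1)$ of the endomorphism of $\prod W_l$ that records the initial products for $l\le j$, the total product, and the final products for $l>j$. These equations successively trivialize $w_0,\dots,w_{j-1}$, then $w_s,\dots,w_{j+1}$, and then $w_j$. Hence $N$ is terminal. ∎

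## 5. Automorphisms of rigid categories

**Lemma 5.1.** *Every automorphism $\phi$ of $\mathsf{Rig}_n$ satisfies $\phi\mathbb F\simeq\mathbb F$.*

*Proof.* Generating maps are essentially surjective, so $\mathbb F$ is projective with respect to them. Hence so is $J=\phi\mathbb F$.

For $n\geq1$, let $N$ be free on an $n$-cell whose source object is the unit. For $n=0$, let $N=0$. By transposing duals, we see that $J$ receives a generating map from a sum $X$ of copies of $\mathbb F$ and $N$. So $J$ is the image of an idempotent $e$ on $X$.

Group completion commutes with $\phi$, and automorphisms of connective spectra preserve the sphere. The group completion of $N$ is zero. Thus $e$ induces an idempotent of rank one on the free abelian group spanned by the copies of $\mathbb F$. Its trace is nonzero, so for the generator $x$ of some copy, $e(x)$ contains $c\ge1$ letters $x$ or $x^*$. Idempotence gives $c\ge c^2$, so $c=1$. The composite $\mathbb F\to J\to\mathbb F$ belonging to this copy is therefore invertible.

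So $\mathbb F$ is a retract of $J$. The same argument for $\phi^{-1}$ shows that $J$ is a retract of $\mathbb F$. A nonzero idempotent of $\mathbb F$ sends $+$ to an object with one point, so it is invertible. ∎

Consequently $\phi$ commutes with $\iota_0$ and preserves the connected objects.

**Lemma 5.2.** *Let $n\ge1$, and let $e:\mathrm{id}\simeq\phi$ be a natural equivalence on connected objects. Then the diagram $\mathbb F^2\to Fc_1\to\mathbb F$ is equivalent to its image under $\phi$. The equivalence can be chosen to be the same on each copy of $\mathbb F$ and to induce $e$ on the quotient $B\mathbb F_{n-1}$.*

*Proof.* Choose an equivalence $\mathbb F\simeq\phi\mathbb F$ and put $J=\phi Fc_1$. The objects of $J$ come from $\mathbb F^2$, so their points have two colours, $0$ and $1$. Each 1-cell has a degeneration in $\mathbb F$. Since $e$ identifies $J/\mathbb F^2$ with $B\mathbb F_{n-1}$, it also has an image and a degree. The images form a submonoid, closed under duals, which generates the objects of $\mathbb F_{n-1}$. So some 1-cell has degree one.

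Choose such a cell $t$ whose degeneration has the least possible number $\ell$ of loops. Applying $\phi$ to the composition map $Fc_1\to F[2]$ gives a map $J\to J\sqcup_{\mathbb F}J$. Write the value of this map on $t$ in terms of equivalences and cells from the two copies of $J$. By the unit laws, exactly one cell from each copy has degree one. Degenerating gives $\ell\ge2\ell$, so $\ell=0$. After passing to an adjoint if necessary, $t$ has image $+$.

The map $J\to\mathbb F$ is an equivalence on group completions. In the exact sequence of group completions for $\mathbb F^2\to J\to B\mathbb F_{n-1}$, the class of $t$ therefore has boundary $\pm(-1,1)\in\mathbb Z^2$. Thus, in the degeneration of $t$, the numbers of arcs from colour $0$ to $1$ and from $1$ to $0$ differ by one.

Whenever one arc ends in the colour in which another begins, join them using evaluation and coevaluation. This creates no loops and does not change the image. It can be continued until a single arc remains. We get a cell $a_0\to a_1$ or $a_0^*\to a_1^*$ with image $+$ and invertible degeneration.

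In the second case, change our equivalence $\mathbb F\simeq\phi\mathbb F$ by $+\mapsto-$. Then compose with an automorphism of $a_0$ to make the degeneration the identity. We obtain a map $u:Fc_1\to J$ of diagrams that induces $e$ on quotients.

The same construction for $\phi^{-1}$ gives a map $v:J\to Fc_1$. By Corollary 4.2(2), both $vu$ and $\phi^{-1}(uv)$ send $f$ into $M_1$. They are therefore invertible, and so is $u$. ∎

**Theorem 5.3.** *The group $\operatorname{Aut}(\mathsf{Rig}_n)$ is contractible.*

*Proof.* Since $\mathsf{Rig}_n$ is semiadditive, a product-preserving functor from it to $\mathsf{Cat}_n$ lifts uniquely to commutative monoids [GGN15, §2]. The forgetful functor is corepresented by $F|\Theta_n$. So equivalences $\mathrm{id}\simeq\phi$ correspond to equivalences $F\simeq\phi F$ on $\Theta_n$. For $n=0$ the theorem now follows from Lemma 5.1 and the triviality of $G_0$. We proceed by induction.

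First let $\zeta$ be an automorphism of the identity functor. It is trivial on connected objects by induction. So $\zeta(f)\in M_1$ by Corollary 4.2(2), and $\zeta(\alpha_n)\in M_n$ by Corollary 4.2(3).

A natural transformation $c_k\to Fc_k$ on $\mathbb D$ is determined by its top component, since the identities form a union of components in any space of cells. Hence $M_n$ is a contractible component of the space of such transformations. By Proposition 4.3, its preimage in the space of natural transformations $\theta\to F\theta$ on $\Theta_n$ is contractible. We have just seen that $\operatorname{Aut}(\mathrm{id})$ is a nonempty union of components of this preimage. So it is contractible.

Now let $\phi$ be any automorphism. By induction it is trivial on connected objects, so Lemma 5.2 applies. Since $\phi$ preserves pullbacks, Proposition 4.1(1) gives equivalences $F\Sigma X\simeq\phi F\Sigma X$, natural in $X$ and compatible with endpoints. In particular $F\simeq\phi F$ on $\mathbb D$, and hence $R\simeq\phi R$.

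By gluing, Lemma 5.2 also gives $F[s]\simeq\phi F[s]$, compatibly with the $s$ degeneracies to $Fc_1$. The category $F\theta$ is obtained by pulling back the maps $F\Sigma X_l\to Fc_1$ along these degeneracies. So for each individual $\theta$ there is an equivalence $F\theta\simeq\phi F\theta$ over $R\theta$.

By Proposition 4.3, the map $\theta\to R\theta$ therefore lifts uniquely to $\phi F\theta$, because $\phi F\theta\times_{R\theta}\theta\simeq\theta$. This pullback is functorial in $\theta$, so the equivalences are natural. Hence $\phi\simeq\mathrm{id}$. ∎

## 6. Dualities through dualizable objects

An automorphism of $\mathsf{Adj}_n$ preserves products and the terminal object. It therefore acts on commutative monoids and commutes with $\iota_0$. We must check that it preserves rigidity. For $n=1$ this follows from Toën's theorem.

**Lemma 6.1.** *Let $n\ge2$ and $\phi\in\operatorname{Aut}(\mathsf{Adj}_n)$. Then $\phi Lc_1\simeq Lc_1$, compatibly with endpoints, and $\phi$ preserves rigid commutative monoids.*

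*Proof.* The length of a word in $L\theta$ is well defined, as we see by mapping to $B\mathrm{Cosp}_{n-1}$. A generating map into $Lc_1$ must hit a word of length one. It then hits $f$, so it has a section. Thus $Lc_1$ is projective with respect to maps all of whose pullbacks are generating, and so is $J=\phi Lc_1$.

Maps that are surjective on cells are of this kind. So $J$ is a retract of a coproduct of copies of $Lc_n$. Being indecomposable, it is a retract of one copy.

The corresponding idempotent $e$ is bijective on objects, since $J$ has two objects. So it sends both edges to nonempty words. Since $e^2=e$, each letter in those words is sent to a word of length one. Including that edge, and collapsing $c_n$ to $c_1$, gives a composite $Lc_1\to J\to Lc_1$ that sends $f$ to an iterated adjoint. This composite is invertible.

The same argument for $\phi^{-1}$ makes $J$ a retract of $Lc_1$. Its idempotent again has length one, so $J\simeq Lc_1$. We can match the endpoints by using $f\mapsto f^R$.

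Now $\phi$ sends the composition map $Lc_1\to L[2]$ to a word that becomes $f$ when either kind of letter is deleted. This word must be $f_2f_1$. So $\phi$ commutes with taking homotopy 1-categories, and these detect duals. ∎

Thus $\operatorname{Aut}(\mathsf{Adj}_n)$ acts on $\mathsf{Rig}_n$ and fixes the object $\mathbb F_n$, which corepresents $\iota_0$. By Theorem 5.3, the automorphism group of the pair $(\mathsf{Rig}_n,\mathbb F_n)$ is $G_n$. This defines the homomorphism
$$\rho:\operatorname{Aut}(\mathsf{Adj}_n)\to G_n.$$

Concretely, $\phi$ has a unique trivialization on rigid categories. By adjunction this gives a natural equivalence $e:F\phi\simeq F$, whose value at $\mathrm{pt}$ is $\rho(\phi)$. For example, $(-)^{\mathrm{op}}$ is trivialized by $x\mapsto x^*$. So $\rho(\mathrm{op})$ exchanges $+$ and $-$, and $\rho$ is surjective on $\pi_0$.

**Remark 6.2.** A point of the fibre of $\rho$ is an automorphism $\phi$ with an equivalence $e:F\phi\simeq F$ over $\mathbb F$. This gives natural maps $\phi C\to TC$. Since $\operatorname{Aut}(F)$ is contractible, the automorphisms of $F$ over $\mathbb F$ form the space $\Omega G_n$. Hence a path in the fibre from the identity to $(\phi,e)$ is a natural equivalence $C\simeq\phi C$ over $TC$. Likewise, $\Omega\rho$ is the restriction to unions of components of the map
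$$\operatorname{Nat}_{\Theta_n}(\mathrm{id},L)\to\operatorname{Nat}_{\Theta_n}(\mathrm{id},T).$$

**Theorem 6.3.** *The homomorphism $\rho$ is bijective on $\pi_i$ for $i\ge n$.*

*Proof.* The functor $L\theta\to T\theta$ is an equivalence on $\iota_0$, by Corollaries 2.5(1) and 4.2(1). By Theorem 3.1 and descending induction, it is $(n-k-2)$-truncated on each space of $k$-cells with fixed boundary, for $1\le k\le n$. So every map $\operatorname{Map}(\theta',L\theta)\to\operatorname{Map}(\theta',T\theta)$ is $(n-3)$-truncated. The same then holds for their end, which is the map in Remark 6.2. This gives the claim for $n\ge2$. For $n=1$ that map is an equivalence with contractible domain, which also gives the claim. ∎

In particular $G_1^0$ is contractible. This completes the proof of Theorem 1.2.

## 7. Equivalences through h-cobordisms

*From now on we assume that $\mathbb F_m\simeq\mathrm{Bord}_m^{\mathrm{fr}}$ for $m\le n$*, with the bordism categories of [Lu09, CS19]. We use this only to prove the next lemma.

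**Lemma 7.1.**

1. *Let $1\le d<n$. Let $W$ be a $d$-cell of $\mathbb F_{d+1}$ that is an endomorphism of an iterated identity of $+$. If its underlying space is contractible, then $W$ is invertible.*
2. *For $2\le m\le n$, the space $K_m$ is $(m-3)$-connected and $\pi_{m-2}K_m$ is cyclic. For $m=2$ this refers to the group $K_2=\Omega G_2$.*

*Proof.* Let $W$ be a $d$-dimensional h-cobordism, trivial on the boundary, that starts at a disc. If $d\le3$, it is a product by the Poincaré conjecture. If $d\ge5$, it is an invertible bordism by Stallings [St65].

If $d=4$, then $W$ is a homotopy 4-ball bounded by $S^3$. It is h-cobordant relative to its boundary to a product, because every homotopy 4-sphere is h-cobordant to $S^4$ [KM63]. That 5-dimensional h-cobordism is invertible. Framings extend uniquely over h-cobordisms, so these statements also hold with framings. This proves (1).

For (2), let $1\le d\le m-1$. We show that
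$$\pi_d(SO(m),SO(m-1))\to\pi_d(G^0_m,G^0_{m-1})=\pi_{d-1}K_m$$
is onto. This suffices, since the domain is $\pi_dS^{m-1}$. For $d=1$, it holds because an automorphism of $+$ is a framed interval.

For $d\geq2$, a class is represented by an invertible $(d-1)$-cell $V$ of $\mathrm{Bord}^{\mathrm{fr}}_{m-1}$ and an invertible $d$-cell $W$ of $\mathrm{Bord}^{\mathrm{fr}}_m$ from the identity to $V$. Mapping to cospans shows that $W$ is an h-cobordism. By the above, after replacing it by an equivalent cell, it is invertible as a $d$-dimensional bordism.

Extend the $(m-1)$-framing of $V$ over $W$. This gives an equivalence in $\mathrm{Bord}^{\mathrm{fr}}_{m-1}$ from a framed disc to $V$. Using it, we replace $(V,W)$ by a disc with an $(m-1)$-framing and a product with an $m$-framing. Such a pair comes from $\pi_d(SO(m),SO(m-1))$. ∎

Call a cell of $T\theta$ with boundary in $\theta$ **algebraic** if it comes from a cell of $L\theta$ with that boundary. The next lemma says that the first homotopy group of $K_m$ is algebraic.

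**Lemma 7.2.** *If $n\geq2$, every component of $K_2$ contains some $f^{(2j)}$. For $3\le m\le n$, the group $\pi_{m-2}K_m$ is generated by the image of a class*
$$r_m\in\pi_{m-2}\bigl(\iota_0(L_mc_1(0,1)),f\bigr)$$
*that becomes trivial in $L_{m+1}c_1$.*

*Proof.* Put $b_1=f$, and let $b_{k+1}$ be the unit of $b_k\dashv b_k^R$ in $L_mc_1$. For $m\ge3$, put $b=b_{m-2}$ and $a=b_{m-1}$. As in Lemma 3.2, both $a^L$ and $a^R$ are counits for $b^R\dashv b$. So they differ by a unique automorphism of $b$.

Taking mates identifies the cells parallel to $b_{k+1}$ with the endomorphisms of $b_k$. Hence our automorphism of $b$ is a whiskering of a unique class $r_m$. In $L_{m+1}c_1$ we have $a^L\simeq a^R$, so $r_m$ becomes trivial there.

We detect $r_m$ by Euler characteristics. Send an $m$-cell $X\to M\leftarrow Y$ of $\mathrm{Cosp}_m$ to $\chi(M)-\chi(X)$. This is additive for all compositions and for disjoint union. It therefore defines a symmetric monoidal functor to $K(\mathbb Z,m)$. Map $Fc_1$ to $\mathrm{Cosp}_m$ by sending $f$ to $\varnothing\to\mathrm{pt}\leftarrow\mathrm{pt}$. We get a relative class
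$$\chi\in H^m(|Fc_1|,|\iota_{m-1}Fc_1|;\mathbb Z)$$
on classifying spaces.

The absolute class vanishes, by the universal property of $Fc_1$. So $\chi$ is the coboundary of some $w\in H^{m-1}(|\iota_{m-1}Fc_1|;\mathbb Z)$. Evaluating $w$ on two parallel $(m-1)$-cells gives an integer $w(x,y)$. It is additive and invariant under whiskering, and it equals $\chi$ on any $m$-cell $x\to y$.

Let an $(m-1)$-cell $x$ map to $X\to M\leftarrow Y$. The unit $1\to x^Rx$ has $\chi$ equal to $\chi(M)-\chi(X)$. The counit $x^Lx\to1$ has apex $M$ and source $M\cup_YM$, so it has $\chi$ equal to $\chi(Y)-\chi(M)$. Hence
$$w(x^L,x^R)=\chi(Y)-\chi(X).$$
Every $b_k$ maps to $\varnothing\to\mathrm{pt}\leftarrow\mathrm{pt}$. Taking $x=a$, we find that the homomorphism $w(\mathrm{id},-):\pi_{m-2}K_m\to\mathbb Z$ sends $r_m$ to $\pm1$. The group is cyclic, so $r_m$ generates it.

For $m=2$, the components of $K_2$ are those of $\gamma f\gamma^{-1}$ with $\gamma\in\pi_1G_2$. The integer $w(f,\gamma f\gamma^{-1})$ is additive in $\gamma$. The cells $f^{(2j)}$ lie in $K_2$ by Corollary 4.2(2), and the formula gives $w(f,f^{(2j)})=-j$. Since the group is cyclic, they exhaust it. ∎

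**Theorem 7.3.** *For $\theta',\theta\in\Theta_n$, the map $\operatorname{Map}(\theta',L_n\theta)\to\operatorname{Map}(\theta',T_n\theta)$ has contractible fibre over each functor $\theta'\to\theta$.*

*Proof.* We prove two statements for every $d$-cell $u$ of $\theta$.

* **(A)** Every automorphism of $u$ in $T_n\theta$ is algebraic.
* **(B)** A cell of $L_n\theta$ that is parallel to $u$, and equivalent to it in $T_n\theta$, is equivalent to it in $L_n\theta$.

These suffice. Indeed, by (B) for $\mathrm{id}_u$, lifts of an automorphism and of its inverse are inverse to each other. Applying (A) and (B) to all iterated identities then shows that the map on cells parallel to $u$ has contractible fibre over $u$. The theorem follows by induction over the generating cells of $\theta'$.

For $d\ge n-1$ both statements follow from Theorem 3.1. For $d=0$ they follow from Corollaries 2.5(1) and 4.2(1). So let $1\le d\le n-2$.

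Write $P_n(u)$ for the space of cells of $T_n\theta$ parallel to $u$. Let $\theta=[s](X_1,\dots,X_s)$. Suppose that $u$ runs from $i$ to $j$, with components $u_l$ in $X_l$, and let $\bar u$ be its projection to $[s]$. Proposition 4.1(1) and Corollary 2.5(3) give a fibre sequence
$$\prod_{i<l\le j}P_{n-1}(u_l)\to P_n(u)\to P_n(\bar u),\tag{7.4}$$
natural in $n$. On the $L_{n-1}X_l$ its first map is given by composition in $L_n\theta$, as one checks on the generators $X_l$. So it preserves algebraic cells.

*Proof of (A).* By Corollary 4.2(4), $\pi_1P_n(\bar u)=(\pi_dK_n)^{j-i}$. This vanishes unless $d=n-2$, when it is generated by copies of $r_n$. Each copy lifts to an algebraic automorphism of $u$: apply $r_n$ to the corresponding edge of the 1-dimensional source of $u$, and whisker. Thus the map $\pi_1P_n(u)\to\pi_1P_n(\bar u)$ is onto, already on algebraic automorphisms. Its kernel is algebraic by (7.4) and induction on $d$.

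To prove (B) we lower the dimension until Theorem 3.1 applies. We need the following claim.

* **(C)** Let $\theta\in\Theta_{d+1}$ and $d+2\le n$. Suppose that $\tau\in P_{d+1}(u)$ becomes equivalent to $u$ in $P_n(u)$. Then $\tau$ comes from a cell of $L_{d+1}\theta$ that becomes equivalent to $u$ in $L_{d+2}\theta$.

*Proof of (C).* Let $\bar\tau$ be the projection of $\tau$ to $T_{d+1}[s]$.

Suppose first that $d=1$. Counting points and loops shows that $\bar\tau$ lies in $K_2^{j-i}$. By Lemma 7.2 it is a composite of cells $f_l^{(2k_l)}$. By Proposition 4.1(1) and Corollary 4.2(1), its lifts are the composites of cells $x_l^{(2k_l)}$, where $x_l$ is an object of $X_l$. The hypothesis forces $x_l=u_l$. Double adjoints of 1-cells are trivial in $L_3\theta$, so the claim holds.

Now let $d\ge2$. We first show that $\bar\tau$ is invertible. Its image $z$ is a $(d-1)$-cell of $\mathbb F_d^s$ that becomes an identity in $\mathbb F^s_{n-1}$. By Lemma 7.1(1) and Corollary 2.5(3), $z$ is an element of $(\pi_{d-1}G_d)^{j-i}$. The map $\pi_{d-1}G_{d+1}\to\pi_{d-1}G_{n-1}$ is injective by Lemma 7.1(2). So $z$ dies in $G_{d+1}$, and lifts to $(\pi_{d-1}K_{d+1})^{j-i}$.

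Composing $\bar\tau$ with the inverse of this lift gives a cell in the fibre $\prod W_l$ of Proposition 4.1(2). Its components become invertible in $\mathbb F_n$. So they are invertible, again by Lemma 7.1(1) and Corollary 2.5(3). Hence $\bar\tau$ is invertible.

By Lemma 7.2, $\bar\tau$ is now a product of powers of copies of $r_{d+1}$. As in (A), these lift to invertible cells of $L_{d+1}\theta$, which become trivial in $L_{d+2}\theta$. After composing with their inverses, we may assume that $\bar\tau$ is trivial. Then $\tau$ comes from a tuple $(\tau_l)$ in the fibre of (7.4). Since $\pi_1P_n(u)\to\pi_1P_n(\bar u)$ is onto, each $\tau_l$ becomes equivalent to $u_l$ in $P_{n-1}(u_l)$. The claim follows by induction on $d$.

*Proof of (B).* Let $t$ be the given cell. Let $\theta_0\in\Theta_{d+1}$ be the $(d+1)$-dimensional source of $\theta$. It is a retract of $\theta$ containing all cells of dimension at most $d$. By Lemma 2.3, $t$ lifts to a cell $t_0$ of $L_{d+1}\theta_0$ parallel to $u$.

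Using the retraction, we see that (C) applies to the image of $t_0$ in $T_{d+1}\theta_0$. It gives a cell with the same image that becomes equivalent to $u$. By Theorem 3.1 in dimension $d+1$, that cell is equivalent to $t_0$. So $t\simeq u$. ∎

## 8. Classification of dualities

Fix a point $(\phi,e)$ of the fibre of $\rho$, as in Remark 6.2. We use $e$ to identify $F\phi C$ with $FC$. Call $C$ **fixed** if there is an equivalence $C\simeq\phi C$ over $TC$.

Suppose that $L\theta$ is fixed for every $\theta\in\Theta_{k-1}$. By Theorem 7.3, these equivalences are unique and assemble into a natural one. Taking colimits gives a natural equivalence $LY\simeq\phi LY$ over $TY$ for all $(k-1)$-categories $Y$. Put
$$D=L\partial c_k,\qquad E=Lc_k,\qquad S=Lc_{k-1},\qquad J=\phi E .$$
Then both $E$ and $J$ lie under $D$ and over $S$, and $FJ=FE$.

By Corollary 4.2(5), each $k$-cell of $FE$ determines a 1-cell of $F_mc_1$, where $m=n-k+1$. So it has a degree, and an underlying 1-manifold whose endpoints have two colours.

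**Lemma 8.1.** *Let $1<k<n$. For each $k$-cell $x$ of $J$, there is a $k$-cell $x'$ of $E$ with the same boundary in $D$, the same projection to $S$, and $\deg x'\le\deg x$.*

*Proof.* The boundary of $x$ lifts uniquely to $D$, by Corollary 2.5(2) and the hypothesis on $\phi$. By Lemma 2.3 we may assume that it comes from $L_k\partial c_k$, and that its own boundary comes from $L_k\partial c_{k-1}$. Colour changes only at a bead labelled by $f$ or one of its adjoints. So at most $\deg x$ of the arcs of $x$ have ends of different colours.

By induction on cells, the projection of $x$ to $S$ is a vertical composite
$$y_0\to y_1\to\dots\to y_r$$
of iterated adjoints of $k$-cells of $L_kc_{k-1}$. Each $y_i$ is itself a composite of cells of $L_k\partial c_{k-1}$ and iterated adjoints of $\alpha_{k-1}$. The latter are the points of $y_i$. So every colouring of these points is realized by a lift of $y_i$ to $L_k\partial c_k$.

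For each arc with differently coloured ends, insert an identity step at $y_0$ or $y_r$ in which one of its ends changes colour. We can then colour the remaining $y_i$ so that every arc of every original step has a single colour. Choose lifts realizing these colourings, keeping the given lifts at the two extremes.

Each step is now an iterated adjoint of a $k$-cell of $L_kc_{k-1}$ with lifted boundary, whose 1-manifold lifts compatibly to $F_1c_1$. The original steps need no beads. Each inserted step needs one bead; if the bead points the wrong way, we regard the step as the adjoint of its reverse.

By Corollary 4.2(5) and Theorem 3.1, both in dimension $k$, these data lift to $k$-cells of $L_kc_k$. Map them to $E$, take the appropriate adjoints, and compose to obtain $x'$. ∎

**Lemma 8.2.** *Let $1<k<n$. There is a map $q:J\to E$, under $D$ and over $S$, such that $Fq(\alpha_k)$ has degree at most one.*

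*Proof.* Factor $D\to J$ as $D\to X_0\to X\to J$, with the last map surjective on all cells. Here $X_0$ is obtained by attaching $k$-cells in $\mathsf{Adj}_n$, and $X$ by then attaching cells of dimensions $k+1,\dots,n$. By Lemma 2.3, every map $L\partial c_k\to X$ factors through $D$.

First we find a section of $X\to J$ under $D$. The map $\phi^{-1}X\to E$ is generating. Since $\phi$ fixes $L\partial c_k$, the boundary of every $k$-cell of $\phi^{-1}X$ comes from $D$.

Consider the $k$-cells of $E$ that lift to $\phi^{-1}X$ compatibly with the unique lift of their boundary to $D$. They include the $k$-cells of $D$, and they are closed under composition and adjoints. Together with all lower cells, and all higher cells between them, they form a subobject of $E$. It contains the image of $\phi^{-1}X$, so it is all of $E$. In particular $\alpha_k$ lifts. Applying $\phi$ gives a section $\sigma:J\to X$ under $D$.

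Next we show that $\sigma$ lands in $X_0$. Map $X$ to $V=B^{k+1}\mathrm{Cosp}_{n-k-1}$, trivially on $X_0$, by giving each further generator a point as its apex. By Lemma 2.4, $X_\varnothing=X_0$. Since $V$ is rigid and $FJ=FE$, maps $J\to V$ that are trivial on $D$ correspond to $k$-cells of $V$ with trivial boundary. These form a contractible space. So $\sigma$ factors through $X_\varnothing$.

Finally, define $X_0\to E$, under $D$ and over $S$, by sending a generator over $x\in J$ to the cell $x'$ of Lemma 8.1. Let $q$ be its composite with $\sigma$. Degree is additive, so by induction on cells, each $k$-cell of $FX_0$ has degree in $FE$ at most its degree in $FJ$. Apply this to $F\sigma(\alpha_k)$, which has degree one in $FJ$. ∎

**Proposition 8.3.** *For every point $(\phi,e)$ of the fibre of $\rho$, every $L\theta$ with $\theta\in\Theta_n$ is fixed.*

*Proof.* We treat $\Theta_k$ by induction on $k$, for all $(\phi,e)$ at once. The case $k=0$ is trivial. Every object of $\Theta_k$ is obtained from a $(k-1)$-category by attaching $k$-cells. So it suffices to find an equivalence $E\simeq J$ under $D$ and over $TE$.

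Suppose $k<n$. There is a map $q:J\to E$, under $D$ and over $S$, for which $Fq(\alpha_k)$ has degree at most one. For $k>1$ this is Lemma 8.2. For $k=1$ we take the equivalence of Lemma 6.1, which induces an automorphism of the quotient $B\mathbb F_{n-1}$.

By Corollary 4.2(5), the cell $Fq(\alpha_k)$ amounts to a 1-cell $0\to1$ of $T_mc_1$. It lies in $K_m$ by Corollary 4.2(2). If $m\ge3$, then $K_m$ is connected. If $m=2$, the cell is some $f^{(2j)}$ by Lemma 7.2, and we compose $q$ with the automorphism $\alpha_k\mapsto\alpha_k^{(-2j)}$ of $E$. In either case we obtain a map $J\to E$ under $D$ and over $TE$.

If $k=n$, Theorem 3.1 for $J$ lifts $\alpha_n$ to $J$. This gives a map $E\to J$ under $D$ and over $TE$.

In both cases, the same construction for $\phi^{-1}$ gives a map over $TE$ in the other direction. One composite is an endomorphism of $E$ over $TE$, and the other becomes one after applying $\phi^{-1}$. By Theorem 7.3, both are identities. ∎

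We can now finish the proof of Theorem 2.2, and hence of Theorem 1.1.

**Theorem 8.4.** *If the framed cobordism hypothesis holds in dimensions at most $n$, then*
$$\rho:\operatorname{Aut}(\mathsf{Adj}_n)\to G_n\simeq\operatorname{Aut}^{\otimes}(\mathrm{Bord}_n^{\mathrm{fr}})$$
*is an equivalence of groups.*

*Proof.* We saw in Section 6 that $\rho$ is surjective on $\pi_0$. Let $(\phi,e)$ be a point of its fibre. By Proposition 8.3 and Theorem 7.3, the natural map $\theta\to T\theta$ has a contractible space of natural lifts to $\phi L\theta$. Such a lift induces an equivalence $L\simeq\phi L$ on $\Theta_n$, and hence an equivalence $\mathrm{id}\simeq\phi$. By Remark 6.2, the space of paths in the fibre from the identity to $(\phi,e)$ is therefore contractible. So the fibre is contractible. ∎
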